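\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\hat e}
\newcommand{\Rea}{\operatorname{Re}}

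\begin{document}

\title{\textbf{Long-time tails for quenched random\\
Lorentz gases and tubes}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the billiard dynamics in the plane ($d=2$) or in an infinite
cylinder ($d=1$), divided into cells that hold independent random
configurations of dispersing scatterers. The horizon is finite, and neither
the density nor the disorder is assumed to be small. We prove that the
autocorrelation of the free flight after $n$ collisions is
$-(c+o(1))\,n^{-1-d/2}$. This is the long-time tail predicted by Ernst and
Weyland in 1971, and $c$ has the form given by mode-coupling theory. We show
that $c>0$ unless all periodic gases made of the same cells have the same
conductivity. In real time the same law holds for the velocity
autocorrelation with its high frequencies filtered out, and the mean square
displacement has a correction of order $\log t$, respectively $\sqrt t$.
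\end{abstract}

\section{Introduction}

A Lorentz gas is a point particle that travels at unit speed among
infinitely many fixed convex scatterers and is reflected elastically by them.
When the domain is unbounded in one direction only, it is called a Lorentz
tube.

A simple example is obtained from a periodic array of discs, dense enough to
keep the free flights bounded, by displacing each disc a little and
independently of the others. The displacements are drawn once and for all.
The disorder is thus \emph{quenched}, and the motion is deterministic.

Without disorder, correlations decay exponentially fast \cite{y,bdl}. Ernst
and Weyland \cite{ew} argued, from kinetic theory at low density, that
disorder changes this completely. The velocity autocorrelation should become
negative and decay only like
\[
  -\,t^{-1-d/2},
\]
where $d$ is the number of unbounded directions. This is the counterpart of
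the long-time tails found in fluids by Alder and Wainwright \cite{aw}. Ernst,
Machta, Dorfman and van Beijeren \cite{emdb} extended the prediction beyond
low density with a phenomenological mode-coupling theory, in which the
amplitude is set by the spatial fluctuations of the conductivity. The law has
been observed numerically \cite{hf} and derived for solvable one-dimensional
stochastic models \cite{vb}. To our knowledge it has not been proved for any
billiard.

\medskip

The starting point of this paper is the work of Seri, Lenci, Degli Esposti
and Cristadoro \cite{sldc}, who proved, following \cite{cls}, that quenched
random Lorentz tubes are almost surely recurrent and have $K$-mixing return
maps. For planar aperiodic gases, recurrence implies ergodicity \cite{l1} and
$K$-mixing \cite{cl}. Quantitative results are available for local
perturbations of a periodic gas \cite{dsv}, for gases with ``lazy gates''
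\cite{dl1}, and in low-density limits \cite{lt}; see also \cite{al} and the
survey \cite{dl2}. None of them gives the decay of correlations of a random
gas at fixed density.

We prove the Ernst--Weyland law for planar gases and tubes with finite
horizon and independent cells. We identify its amplitude and give a criterion
for the amplitude to be non-zero. When time is counted in collisions, the
asymptotics is pointwise. In real time we prove it for the autocorrelation
averaged over a fixed window, and we obtain the corresponding law for the mean
square displacement without averaging. We do not prove the pointwise
asymptotics in real time, which would require estimates at high frequency.

The proof has two parts. The first is deterministic. We project the dynamics
onto the functions that are constant on each cell, in the manner of Zwanzig
and Mori \cite{z,mori}, and show that the memory kernel decays exponentially
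in \emph{every} table. The tools are the Banach spaces of Demers and Zhang
\cite{dz1,dz2,dz3} and a quantitative form of Hopf's argument. Time reversal
then turns the billiard, with no approximation, into a symmetric elliptic
operator on $\Z^d$.

The second part is a problem in stochastic homogenization. For
nearest-neighbor conductances, Gloria, Neukamm and Otto \cite{gno} proved an
upper bound with the right exponent. We need exact asymptotics, for an
operator with infinite range and no maximum principle. We borrow the use of
the logarithmic Sobolev inequality from \cite{mao,bmn}, and that of a
covariance formula of Helffer--Sj\"ostrand type from Mourrat and Otto
\cite{moo}.

Section \ref{sec-res} states the results. Section \ref{sec-flow} divides the
proof into four steps and deduces the main theorem from them. Section
\ref{sec-det} contains the proofs of these steps and of the positivity
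criterion. An example is given in the Appendix.

\section{Mathematical formulation of the results}
\label{sec-res}

The particle moves in $\R^2$ if $d=2$ and in $\R\times(\R/\Z)$ if $d=1$. In
both cases $\Z^d$ acts by translations. Let $\Omega$ be a compact metric
space. Each of its points, a \emph{local configuration}, specifies a
non-empty finite family of compact convex sets. Given
$\om=(\om_x)\in\Omega^{\Z^d}$, the scatterers of the \emph{cell} $x$ are the
sets of $\om_x$ translated by $x$. The configuration $\om$ has law $\PP$,
with expectation $\E$. We assume:

\begin{itemize}
\item[(A1)] The $\om_x$ are independent and identically distributed, and
their law has support $\Omega$.
\item[(A2)] The boundaries of the scatterers are $C^4$ curves with positive
curvature. Their number is locally constant on $\Omega$, and they depend
continuously, in $C^4$, on the local configuration.
\item[(A3)] There is a length such that, for every $\om$, every segment of
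that length meets the interior of a scatterer. For every $\om$ the
scatterers are pairwise disjoint.
\end{itemize}

By compactness, curvatures and free paths are bounded above and below,
uniformly in $\om$. The letters $C,\gamma$ denote positive constants that do
not depend on $\om$.

Let $\cM=\bigsqcup_x\cM_x$ be the collision space, where $\cM_x$ consists of
the outgoing unit vectors on the scatterers of the cell $x$. It has the usual
coordinates $(r,\varphi)$, and the billiard map $T$ preserves
$d\mu=\cos\varphi\,dr\,d\varphi$. Let $q$ be the first coordinate of the
position, and put $\Delta=q\circ T-q$.

We treat two clocks at once. In \emph{collision time} a flight has duration
$\tau=1$, and in \emph{real time} $\tau$ is its length. For either clock set
\[
  m_x=\int_{\cM_x}\tau\,d\mu,\qquad \bar m=\E\, m_0 .
\]
The equilibrium autocorrelation is, respectively,
\[
  \cC(n)=\frac1{\bar m}\,\E\!\int_{\cM_0}\!\Delta\cdot\Delta\circ T^n\,d\mu,
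  \qquad
  \cC(t)=\frac1{\bar m}\,\E\!\int_{\cM_0}\int_0^\tau\! v(u)\,v(u+t)\,du\,d\mu,
\]
where $v(u)$ is the first component of the velocity at time $u$. By the
ergodic theorem, $\cC$ is also the autocorrelation in almost every single
table, for an initial condition spread uniformly over a box whose size tends
to infinity. For $\Rea s>0$ let
\[
  \hat\cC(s)=\tfrac12\,\cC(0)+\sum_{n\ge1}e^{-sn}\cC(n),\qquad
  \text{respectively}\qquad \hat\cC(s)=\int_0^\infty e^{-st}\cC(t)\,dt .
\]

\begin{theorem}\label{thm-main}
Assume \emph{(A1)--(A3)}. There are symmetric $d\times d$ matrices
$\sigma>0$ and $V\ge0$, the same for both clocks, with the following
properties. Set
\begin{equation}\label{ampl}
  D=\frac\sigma{\bar m},\qquad
  c=\frac{\operatorname{tr}(VD^{-1})}{2\,\bar m^2\sqrt{\det(4\pi D)}} .
\end{equation}
Then $\hat\cC(0^+)=D_{11}$, and:
\begin{itemize}
\item[(a)] In collision time, $\cC(n)=-(c+o(1))\,n^{-1-d/2}$ as $n\to\infty$.
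\item[(b)] In real time there is $\delta>0$ such that, for every Schwartz
function $\chi$ with integral $1$ and Fourier transform supported in
$(-\delta,\delta)$,
\[
  (\cC*\chi)(t)=-(c+o(1))\,t^{-1-d/2}\qquad\text{as }t\to\infty .
\]
\end{itemize}
\end{theorem}

The matrix $\sigma$ is the conductivity. The matrix $V$, defined in
(\ref{defV}), measures its fluctuations per unit volume, so (\ref{ampl}) has
the form predicted in \cite{emdb}. For $d=2$ the second component of the
motion is treated in the same way.

A periodic gas has no tail, so some condition is needed to have $c>0$. For a
periodic configuration, define the conductivity as $\bar m\,\hat\cC(0^+)$,
with $\E$ replaced by the average over a period. This is $\bar m$ times the
usual Green--Kubo diffusion coefficient in the first direction.

\begin{theorem}\label{thm-pos}
If two periodic configurations in $\Omega^{\Z^d}$ have different
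conductivities, then $c>0$.
\end{theorem}

This condition involves only the support of the law of a cell. It is verified
for an explicit example in the Appendix.

\begin{corollary}\label{cor-msd}
For either clock, the equilibrium mean square displacement in the first
direction, at time $t\to\infty$, equals
\[
  2D_{11}t+(2c+o(1))\log t\quad(d=2),\qquad
  2D_{11}t+(8c+o(1))\sqrt t\quad(d=1).
\]
\end{corollary}

\section{Flow of the proofs}
\label{sec-flow}

The first step concerns a fixed table. Let $\cL u=u\circ T^{-1}$, and let $P$
replace a function by its $\mu$-average over each $\cM_x$. We identify the
range of $P$ with the functions on $\Z^d$, where $\nabla$ is the forward
difference and $\nabla^*$ its transpose. Put
\[
  Q=(1-P)\cL,\qquad \cK(\zeta)=\sum_{n\ge1}\zeta^n\,P\cL Q^{n-1}P .
\]
The coefficients of $\cK$ form the memory kernel. In Section \ref{ss-tools} we
define a Banach space $\cB$ of distributions on $\cM$, on which $\cL$ and $P$
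are bounded.

\begin{theorem}\label{thm-mem}
There are $C,\kappa_0>0$ and $\theta<1$ such that, for every $\om$:
\begin{itemize}
\item[(a)] $\|Q^n\|_{\cB\to\cB}\le C\theta^n$;
\item[(b)] for $|\zeta|=1$ and finitely supported $f:\Z^d\to\mathbb C$,
\[
  \Rea\int\overline f\,(1-\cK(\zeta))f\,d\mu\ \ge\
  \kappa_0\big(\|\nabla f\|_{\ell^2}^2+|1-\zeta|^2\|f\|_{\ell^2}^2\big).
\]
\end{itemize}
\end{theorem}

The second step expresses $\hat\cC$ through operators on the lattice. A
\emph{field} is a translation-covariant function $F_x(\om)$. We identify it
with $F_0$, so that the square-integrable fields form $H=L^2(\PP)$. The
pairings $\la F,\tilde F\ra=\E[F_0\tilde F_0]$ and
$(f,\tilde f)=\sum_xf_x\tilde f_x$ are bilinear. A prime indicates evaluation
at a second configuration $\om'$. A covariant kernel $\mathsf k$ is
\emph{local} if it is continuous in $\om$ and
\[
  |\mathsf k(x,y)|\le Ce^{-\gamma|x-y|},\qquad
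  |\mathsf k(x,y)-\mathsf k'(x,y)|\le Ce^{-\gamma(|x-z|+|y-z|)}
\]
whenever $\om$ and $\om'$ differ only at $z$. A field is local if the
corresponding diagonal kernel is. Local kernels act on $\ell^2$ and on $H$.

Let $e_k(x)=e^{ik\cdot x}$. A bound on the quadratic form of a local kernel
that holds on $\ell^2$ for all $\om$ also holds for fields, and for products
$e_kF$. To see this, cut off outside a large box, take expectations and
divide by the volume.

Let $\e$ be the first unit vector and $M$ the multiplication by $m$.

\begin{proposition}\label{prop-red}
There is a real symmetric local kernel $a$, acting on vector fields and
independent of the clock, such that $A=\nabla^*a\nabla$ satisfies
$A\ge\kappa_0\nabla^*\nabla$. Put $b=\nabla^*a\e$. For each clock there are a
function $\Gamma(s)$, a local field $h_s$ and a symmetric local kernel $L_s$,
all analytic in a disc $|s|<\delta$, and a local kernel $\Theta$, such that
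\begin{gather}
  \bar m\,\hat\cC(s)=\Gamma(s)-\la b+sh_s,\,L_s^{-1}(b+sh_s)\ra
  \qquad(\Rea s>0),\label{red}\\
  L_s=A+sM+sE_s,\qquad E_s=\Theta\nabla+(\Theta\nabla)^T+O(s).\label{Ls}
\end{gather}
In collision time, $\hat\cC$ extends analytically across
$i\R\setminus2\pi i\Z$.
\end{proposition}

We now introduce the usual objects of homogenization. For $p\in\R^d$ let
$\Psi^p$ be the unique field in $p+\overline{\nabla H}$ with
$\nabla^*a\Psi^p=0$, and define
\[
  \sigma p=\E[a\Psi^p],\qquad\text{so that}\qquad
  p\cdot\sigma p=\la\Psi^p,a\Psi^p\ra\ge\kappa_0|p|^2 .
\]
(For the inequality, apply coercivity to $e_{tp}(1+itF)$ and let $t\to0$.)
The operator $M^{-1}A$ is self-adjoint on $L^2(m\,\PP)$, and its kernel
consists of the constants. Let $\nu$ be the spectral measure of $b/m$, and put
\[
  G_s=(A+sM)^{-1},\qquad \phi_s=-G_sb,\qquad
  \la b,G_sb\ra=\int\frac{\nu(d\lambda)}{\lambda+s}.
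\]
Since $b$ is a divergence, $\int\lambda^{-1}d\nu<\infty$. As in \cite{kv},
the spectral theorem gives
\begin{equation}\label{kv}
  \sqrt s\,\phi_s\to0,\qquad \e+\nabla\phi_s\to\Psi^{\e}
  \qquad\text{in $L^2(\PP)$, as }s\downarrow0 .
\end{equation}
Up to here only the stationarity and ergodicity of $\PP$ are used. In the same
generality we shall check that, for both clocks,
\begin{equation}\label{gk}
  \bar m\,\hat\cC(0^+)=\sigma_{11}.
\end{equation}

The third step uses independence. Let $\E_z$ be the average over $\om_z$,
$\partial_z=1-\E_z$, and $\cN=\sum_z\partial_z$. The operator $\cN$ is
self-adjoint, and $\cN\ge1$ on functions of mean zero. Let $\om'$ be obtained
from $\om$ by resampling $\om_0$, and let $\E'$ average over the new variable.
Define
\begin{equation}\label{defV}
  Y^p=\E'\big(\Psi^p(\om),\,(a-a')\Psi^{\e}(\om')\big),\qquad
  p\cdot Vp=\la Y^p,\cN^{-1}Y^p\ra .
\end{equation}
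We shall see that $Y^p$ belongs to $H$ and has mean zero.

\begin{theorem}\label{thm-spec}
We have $\nu([0,\lambda])\le C\lambda^{1+d/2}$ and, as $t\to\infty$,
\[
  \rho(t):=\int e^{-\lambda t}\,\nu(d\lambda)=(\bar m\,c+o(1))\,t^{-1-d/2}.
\]
\end{theorem}

The fourth step shows that the other terms in (\ref{red}) are less singular.
Let $\Sigma=\{0<|s|<\delta,\ |\arg s|<3\pi/4\}$.

\begin{proposition}\label{prop-exp}
For small $\delta$, $\hat\cC$ extends analytically to $\Sigma$, and there are
constants $c_0,c_1$ such that
\[
  \bar m\,\hat\cC(s)=c_0+c_1s-\int\frac{\nu(d\lambda)}{\lambda+s}+\varrho(s),
  \qquad \varrho(s)=o(|s|^{d/2})\ \text{ as $s\to0$ in }\Sigma .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $\chi$ be as in (b), and consider
\[
  \frac1{2\pi}\int\hat\chi(\vartheta)\,\bar m\,\hat\cC(i\vartheta)\,
  e^{i\vartheta t}\,d\vartheta .
\]
In real time this equals $\bar m\,(\cC*\chi)(t)$, up to a rapidly decreasing
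error. In collision time take $\hat\chi=1$ near $0$ and $t=n$. The integral
then equals $\bar m\,\cC(n)$ up to such an error, by the last assertion of
Proposition \ref{prop-red}.

Insert the expansion of Proposition \ref{prop-exp}. The polynomial
contributes a rapidly decreasing term. The integral against $\nu$ is the
Laplace transform of $\rho$, so it contributes
$-((\rho1_{t>0})*\chi)(t)=-(\bar mc+o(1))\,t^{-1-d/2}$.

By Cauchy's estimates, the $j$-th derivative of $\varrho(i\vartheta)$ is
$o(|\vartheta|^{d/2-j})$. Split its integral with a smooth cutoff at scale
$|\vartheta|=1/t$. The inner part is $o(t^{-1-d/2})$ directly. So is the outer
part, after three integrations by parts.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-msd}]
In real time the mean square displacement is $2\int_0^t(t-u)\cC(u)\,du$. This
is the integral of $2(1-\cos\vartheta t)/\vartheta^2$ against the finite
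measure whose Fourier transform is $\cC$. Take $\hat\chi$ even and equal to
$1$ near $0$. Replacing $\cC$ by $\cC_\chi=\cC*\chi$ then changes the integral
by $O(1)$, and $\int_0^\infty\cC_\chi=\hat\cC(0^+)=D_{11}$. We obtain
\[
  2D_{11}t-2\int_0^tu\,\cC_\chi(u)\,du-2t\int_t^\infty\cC_\chi(u)\,du+O(1),
\]
and Theorem \ref{thm-main}(b) applies. In collision time use the
corresponding sums and Theorem \ref{thm-main}(a).
\end{proof}

\section{The detailed arguments}
\label{sec-det}

When $d=1$ we pass to a finite cover of the cylinder that is much wider than
the flights and the scatterers. This changes no correlation function.
Statements about planar tables are applied to the lift to the plane.

\subsection{Tools from the theory of dispersing billiards}
\label{ss-tools}

The lines $|\varphi|=\pi/2-k^{-2}$, $k\ge k_0$, divide $\cM$ into homogeneity
strips. A \emph{stable curve} is a curve of small length and bounded
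curvature that lies in one strip and has slope $d\varphi/dr$ in a fixed
compact interval of negative numbers. Two such curves in the same strip are
\emph{$\eps$-close} if their $r$-domains overlap and differ by a set of
length at most $\eps$, and the graphs are $\eps$-close in $C^1$ on the common
part.

Fix exponents $0<p_2<p_1\le1/3$ and $p_3,p_4\in(0,1)$ as in
\cite[Sec.~3]{dpz}. For $u\in C^1(\cM_x)$, let $|u|_{w,x}$ be the best
constant in $|\int_Wu\psi|\le|u|_{w,x}|\psi|_{C^{p_1}}$, and let $\|u\|_x$ be
the best constant in the two inequalities
\begin{equation}\label{norm}
  \Big|\int_Wu\psi\Big|\le\|u\|_x\,|W|^{p_3}|\psi|_{C^{p_2}},\qquad
  \Big|\int_Wu\psi-\int_{\tilde W}u\psi\Big|\le\|u\|_x\,\eps^{p_4}|\psi|_{C^{p_1}} .
\end{equation}
Here $W,\tilde W$ range over $\eps$-close stable curves in $\cM_x$, $\psi$ is
a function of $r$, and the integrals are with respect to arclength. Up to
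equivalence, these are the weak and strong norms of Demers and Zhang. Let
$\cB_x$ be the completion for $\|\cdot\|_x$, and let $|u|_x$ be the norm of
$u\,d\mu$ in the dual of $C^1(\cM_x)$. We write $\|u\|$, $|u|_w$, $|u|$ for
the $\ell^2$ norms of these quantities over $x$, and $\cB$ for the space where
$\|u\|<\infty$.

We use the following known facts.

\begin{itemize}
\item[(B1)] \cite{dz1,dz3,dpz} We have $|u|_x\le C|u|_{w,x}\le C^2\|u\|_x$ and
$\|gu\|_x\le C\|g\|_{C^1}\|u\|_x$. The unit ball of $\cB_x$ is totally bounded
for $|\cdot|_{w,x}$.

\item[(B2)] \cite{dz2,dz3,dpz} $\cL$ acts on these spaces and, for some
$\theta_0<1$,
\begin{align*}
 \sup\nolimits_x|\cL^nu|_{w,x}&\le C\sup\nolimits_x|u|_{w,x},\\
 \sup\nolimits_x\|\cL^nu\|_x&\le C\theta_0^n\sup\nolimits_x\|u\|_x
   +C_n\sup\nolimits_x|u|_{w,x}.
\end{align*}

\item[(B3)] \cite[Chs.~4, 5, 7]{cm} For some $\Lambda>1$, $T^n$ contracts
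stable manifolds and $T^{-n}$ contracts unstable manifolds by
$C\Lambda^{-n}$. The maximal homogeneous stable manifolds $W$ form a
measurable partition, and $T$ maps each of them into another. Each is a union
of boundedly many stable curves. The conditional density of $\mu$ on $W$ has
$C^{1/3}$ norm at most $C/|W|$, and $\int_{\cM_x}|W|^{-1}d\mu\le C$.

\item[(B4)] \cite[Thm.~4.3 and Step 3 of Lem.~4.5]{l1} A measurable function
that, on a set of full measure, is constant along local stable and unstable
manifolds is almost everywhere constant on the phase space of each scatterer.
\end{itemize}

\begin{remark}
Fact (B4) is the local ergodicity theorem for aperiodic gases; its proof does
not use recurrence. Facts (B1)--(B3) are stated in the references for
finitely many scatterers on a torus. Their proofs follow one curve, or one
pair of close curves, under the dynamics. The table enters only through the
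cones, the distortion bounds and the one-step expansion, that is, through
hypotheses (H1)--(H5) of \cite{dpz}. The constants in these depend only on
the bounds for the curvature, its derivative and the free path
\cite[Thm.~2.7]{dz2}. Neither the number of scatterers nor mixing is used.
Hence (B1)--(B3) hold for our tables, uniformly in $\om$ and $x$.
\end{remark}

The total boundedness in (B1) is uniform as well. Indeed, a partition of unity
reduces it to arcs of one fixed length, and the norms are invariant under
translations in $r$. Since $C^1$ is dense, for every $\eps>0$ each
$u\in\cB_x$ therefore splits as $u=u^{(1)}+u^{(2)}$, with
\begin{equation}\label{split}
  \|u^{(1)}\|_{C^1}\le C_\eps\|u\|_x,\qquad
  \|u^{(2)}\|_x\le C\|u\|_x,\qquad |u^{(2)}|_x\le\eps\|u\|_x .
\end{equation}

Let $\Pi$ be the conditional expectation on the partition in (B3). Then
$P\Pi=P$ and $\Pi\cL\Pi=\Pi\cL$. On $\cM_x$,
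\begin{equation}\label{Pi}
  |\Pi(gu)|\le C|W|^{-1}|g|_{C^{p_1}(W)}|u|_{w,x},\qquad
  |\Pi u|\le C|W|^{p_3-1}\|u\|_x .
\end{equation}
So $\Pi$ extends to a map $\cB_x\to L^1$, with
$\|\Pi u\|_{L^1}\le C|u|_{w,x}$, and the image of the unit ball is bounded in
$L^{1/(1-p_3)}$.

\begin{lemma}\label{lem-moll}
For some $p_0>0$ and all small $\eps$ there is an operator $S_\eps$ on each
cell with the following properties. Its kernel with respect to $\mu$ is
non-negative, symmetric and positive semidefinite, and $S_\eps1\le1$. Moreover,
\[
  \|S_\eps h\|_{C^1}\le C\eps^{-1}\|h\|_\infty,\quad
  \|S_\eps u\|_{C^1}\le C_\eps|u|_x,\quad
  |u-S_\eps u|_{w,x}\le C\eps^{p_0}\|u\|_x .
\]
\end{lemma}

\begin{proof}
Let $j_\eps$ be a standard even mollifier on $\R^2$, supported in the ball of
radius $\eps$. Let $U$ be the set of points with $\cos\varphi>\eps^{1/4}$ whose
distance from the boundary of every strip exceeds $2\eps$. Set
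\[
  S_\eps u=j_\eps*\Big(\frac{1_U}{\cos\varphi}\;j_\eps*(u\cos\varphi)\Big).
\]
Since $j_\eps*\cos\varphi\le\cos\varphi$, only the last inequality needs proof.

Let $W$ be a stable curve and $|\psi|_{C^{p_1}}\le1$. Then
$\int_W\psi\,S_\eps u$ is an average, over vectors $t_1,t_2$ of length at most
$\eps$, of integrals $\int_{W_0+t_1+t_2}u\tilde\psi$. Here
$W_0=W\cap(U-t_1)$, and $\tilde\psi$ is the translate of $\psi$ multiplied by a
ratio of cosines which is $1+O(\eps^{1/2})$ in $C^1$.

The set $W\setminus W_0$ consists of at most two curves of length
$O(\eps^{1/4})$. These are handled by the first inequality in (\ref{norm}), as
is the case $|W_0|\le\eps^{1/4}$. Otherwise $W_0+t_1+t_2$ is a stable curve in
the same strip as $W_0$, and is $C\eps$-close to it. Also
$|\tilde\psi-\psi|_{C^{p_2}}\le C\eps^{p_1-p_2}$. Now apply both inequalities
in (\ref{norm}).
\end{proof}

In particular, for every $\eps>0$,
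\begin{equation}\label{ehr}
  |u|_{w,x}\le\eps\|u\|_x+C_\eps|u|_x .
\end{equation}

\subsection{A local Poincar\'e inequality}

Consider distributions $u_k$, $|k|\le K$, whose restriction to each cell $y$
lies in $\cB_y$. Put $w_k=\Pi u_k$. We measure their size and their defect by
\begin{gather*}
  \cS=\sup_{k,y}\,(1+|k|+|y|)^{-5}\|u_k\|_y,\\
  \cD=\sum_{-K\le k<K}\ \sum_{|y|\le K}\Big(\|u_{k+1}-\cL u_k\|_y
     +\|w_{k+1}\circ T-w_k\|_{L^1(\cM_y)}\Big).
\end{gather*}
We write $\cS_x,\cD_x$ for the same quantities centered at the cell $x$.

\begin{lemma}\label{lem-poin}
For every $\eta>0$ there is $K$ such that, for all $\om$ and all $(u_k)$,
\[
  \inf_{\alpha\in\mathbb C}\ \sum_{k=0,1}\ \sum_{|y|\le1}|u_k-\alpha|_y
  \ \le\ \eta\,\cS+K\cD .
\]
\end{lemma}

\begin{proof}
It suffices to treat real $u_k$. Suppose that the inequality fails for some
$\eta$ and each $K=j$. We get configurations $\om^j$ and sequences $u^j_k$ for
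which the left side is $1$, while $\cS\le1/\eta$ and $\cD\to0$. We may assume
that $\om^j\to\om$. Identify the phase spaces by normalized arclength. Then
each iterate of the billiard map of $\om^j$ converges almost everywhere to
that of $\om$. We mostly omit the index $j$.

\emph{Step 1: $|u_k-w_k|_y\to0$ for fixed $k,y$.} Let $g$ be supported in
$\cM_y$, with $\|g\|_{C^1}\le1$, and fix $l\ge1$. Since $\cD\to0$,
\[
  \int g\,(u_k-w_k)=\int g\circ T^l\,(u_{k-l}-w_{k-l})+o(1).
\]
On each stable manifold, $g\circ T^l$ is within $C\Lambda^{-l}$ of a constant
in $C^{p_1}$. By (\ref{Pi}), the last integral is at most
$C_{k,y}\,l^{7}\Lambda^{-l}$ in modulus. Let $j\to\infty$, then $l\to\infty$.

\emph{Step 2: regularity.} Let $h_k=\tanh w_k$, and drop the index $k$. The
functions $h$ and $w-h$ are non-decreasing functions of $w$ that vanish at
$w=0$. Hence
\[
  \int(w-h)(h-S_\eps h)\,d\mu\ge0,
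\]
as one sees by symmetrizing the kernel of $S_\eps$ and using $S_\eps1\le1$.
Since $0\le S_\eps\le1$ as an operator and $\Pi h=h$, we get, on $\cM_y$,
\begin{align*}
  \int(h-S_\eps h)^2&\le\int h\,(h-S_\eps h)\le\int w\,(h-S_\eps h)\\
  &=\int h\,\Pi(u-S_\eps u)+\int(u-w)\,S_\eps h .
\end{align*}
Lemma \ref{lem-moll} and Step 1 now give
\begin{equation}\label{reg}
  \limsup_j\|h_k-S_\eps h_k\|^2_{L^2(\cM_y)}\le C\eps^{p_0}(1+|k|+|y|)^5 .
\end{equation}

\emph{Step 3: Hopf's argument.} By (\ref{reg}) and the Arzel\`a--Ascoli
theorem we may assume that each $h^j_k$ converges in $L^2$ on every cell. Call
the limit $h_k$. In the table $\om$ we have $h_{k+1}\circ T=h_k$. Take
$\eps=|k|^{-10/p_0}$ in (\ref{reg}) and pass to the limit. This gives
functions $g_k$, with Lipschitz constant $C|k|^{10/p_0}$ on each scatterer,
such that
\[
  \|h_0-g_k\circ T^k\|^2_{L^2(\cM_y)}\le C_y|k|^{-3}.
\]
So $g_k\circ T^k\to h_0$ almost everywhere as $k\to\pm\infty$. By the
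exponential contraction in (B3), $h_0$ satisfies the hypothesis of (B4). The
same holds for every $h_k$, which therefore takes a single value $h_k(O)$ on
each scatterer $O$.

Call $O$ and $\tilde O$ adjacent if a set of flights of positive measure joins
them. Then $h_{k+1}(\tilde O)=h_k(O)$. The adjacency graph is connected, as one
sees by following a generic line. It also contains a triangle (cf.\
\cite{cl}). Indeed, from a generic point of $\partial O$, turn the velocity
until the target scatterer changes. The limiting ray is tangent to one
scatterer and then hits another transversally, and these two are adjacent to
each other and to $O$.

Hence all the $h_k$ are equal to one constant. By the uniform integrability
that follows from (\ref{Pi}), the $w_k^j$ converge in $L^1$, on every cell, to
one finite constant. With Step 1, this contradicts the normalization.
\end{proof}

\subsection{Proof of Theorem \ref{thm-mem}}

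\emph{(a)} A flight changes the cell by a bounded amount. So (B2), applied to
restrictions of $u$, gives $\|\cL^nu\|\le Cn^d\theta_0^n\|u\|+C_n|u|_w$. Every
term of $Q^n-\cL^n$ contains a factor $P$, which is bounded from $|\cdot|_w$ to
$\|\cdot\|$. With (\ref{ehr}), for every $\eps>0$ we find $n(\eps)$ such that
\begin{equation}\label{ly}
  \|Q^{n(\eps)}u\|\le\eps\|u\|+C_\eps|u| .
\end{equation}
Let $\mathcal U$ be the set of $u$ with $\sum_x\|u\|^2_{C^1(\cM_x)}\le1$, and put
\[
  \ell_n=\sup_\om\|Q^n\|,\qquad
  \tilde\ell_n=\sup_\om\sup_{u\in\mathcal U}\|Q^nu\| .
\]
Since $Q$ is a contraction of $L^2(\mu)$, we have $|Q^nu|\le C$ on
$\mathcal U$. Iterating (\ref{ly}) shows that $\tilde\ell_n$ is bounded. By
(\ref{split}) and (\ref{ly}) there is $n_0$ with
\[
  \ell_{n+n_0}\le C\tilde\ell_{n+n_0}+\tfrac12\ell_n .
\]
So $\ell_n$ is bounded. It remains to show that $\tilde\ell_n\to0$, for then
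$\ell_n\to0$, and $\ell_n$ is submultiplicative.

Let $u\in\mathcal U$, $v_n=Q^nu$ and $w_n=\Pi v_n$. Then
$w_{n+1}=(1-P)\Pi\,\cL w_n$, and $(1-P)\Pi$ is an orthogonal projection.
Therefore
\[
  \sum_n\|w_{n+1}\circ T-w_n\|_{L^2}^2
  =\sum_n\big(\|w_n\|_{L^2}^2-\|w_{n+1}\|_{L^2}^2\big)\le C .
\]
Also $v_{n+1}-\cL v_n=P(w_{n+1}-\cL w_n)$. Fix $\eta$, the corresponding $K$,
and an integer $J$. Among $J$ disjoint blocks of $2K+1$ times there is one,
centered at some $n\le(2K+1)J$, for which the sequence $u_k=v_{n+k}$ has
$\sum_x\cD_x^2\le C_K/J$. Moreover $\sum_x\cS_x^2\le C$, with $C$ independent
of $K$. Since $Pv_n=0$, Lemma \ref{lem-poin} gives
$|v_n|\le C\eta+C_KJ^{-1/2}$. By (\ref{ly}) and the boundedness of $\ell_n$,
\[
  \limsup_{n\to\infty}\tilde\ell_n\le C\eps+C_\eps\big(C\eta+C_KJ^{-1/2}\big).
\]
Let $J\to\infty$, then $\eta\to0$, then $\eps\to0$.

\medskip
\emph{(b)} Let $u=\sum_{n\ge0}\zeta^nQ^nf$ and $w=\Pi u$. Then $Pw=f$ and
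$u-\zeta\cL u=(1-\cK(\zeta))f$.

We first check that $w\in L^2$. The identity
$Q^nf=\cL^nf-\sum_{j=1}^n\cL^{n-j}P\cL Q^{j-1}f$ and (a) show that the $Q^nf$
are uniformly bounded. By (a) and (\ref{Pi}), $\Pi Q^nf$ is exponentially small
in $L^1$. Hence it is exponentially small in $L^2$.

Applying $\Pi$ gives
$(1-\cK(\zeta))f=w-\zeta\Pi\cL w=\Pi\cL(w\circ T-\zeta w)$. Consequently
\[
  \mathcal E:=\Rea\int\overline f\,(1-\cK(\zeta))f
  =\Rea\int\overline w\,(w-\zeta\cL w)=\tfrac12\|w\circ T-\zeta w\|^2_{L^2},
\]
and $\|u-\zeta\cL u\|^2\le C\mathcal E$. Since $Q$ annihilates constants,
$\|u-f\|\le C\|Qf\|\le C\|\nabla f\|_{\ell^2}$.

Apply Lemma \ref{lem-poin}, centered at $x$, to $u_k=\zeta^{-k}u-f_x$. Taking
cell averages, we get
\[
  |\nabla f(x)|+|1-\zeta||f_x|\le C(\eta\cS_x+K\cD_x).
\]
Here $\sum_x\cD_x^2\le C_K\mathcal E$. Furthermore
$\|u_k\|_y\le\|u-f\|_y+C|f_y-f_x|+C|k||1-\zeta||f_x|$, so that
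\[
  \sum_x\cS_x^2\le C\big(\|\nabla f\|_{\ell^2}^2+|1-\zeta|^2\|f\|_{\ell^2}^2\big).
\]
Square, sum over $x$, and take $\eta$ small. \qed

\subsection{Proof of Proposition \ref{prop-red} and of (\ref{gk})}

\emph{The operators.} If $F$ is a smooth function of the two endpoints of a
flight, then $\cL[F]u:=\cL(Fu)$ is bounded on $\cB$. To see this, expand $F$
on each pair of scatterers in a double Fourier series in $r$ and $r\circ T$,
and use (B1). Put
\[
  \cL_s=\cL[e^{-s\tau}],\qquad \cV_s=\cL[\Delta_s],
\]
where $\Delta_s=e^{-s/2}\Delta$ in collision time and
$\Delta_s=\Delta(1-e^{-s\tau})/(s\tau)$ in real time. By Theorem
\ref{thm-mem}(a), the series
\[
  \cR_s=\sum_{n\ge0}\big((1-P)\cL_s\big)^n(1-P)
\]
converges exponentially fast on $\cB$ for $|s|<\delta$. In collision time it
does so for $\Rea s>\log\theta$. Define
\begin{gather*}
  \cK_s=P(\cL_s+\cL_s\cR_s\cL_s)P,\\
  L_s(x,y)=\int_{\cM_x}(1-\cK_s)1_{\cM_y}\,d\mu,\qquad
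  B_s(x)=\int_{\cM_x}(1+\cL_s\cR_s)\cV_s1\,d\mu .
\end{gather*}
The $n$-th term of each series has range $O(n)$, is continuous in $\om$, and
depends only on the cells within distance $O(n)$. So $L_s$ and $B_s$ are
local, and analytic in $s$. In collision time $\cK_s=\cK(e^{-s})$.

The time reversal $(r,\varphi)\mapsto(r,-\varphi)$ commutes with $P$. It
conjugates $\cL_s$ to its transpose, hence also $\cR_s$, and it conjugates
$\cV_s$ to minus its transpose. In particular $L_s$ is symmetric.

Set $A=L_0$. It does not depend on the clock, it annihilates constants, and it
is coercive by Theorem \ref{thm-mem}(b). We have
\[
  (f,Af)=-\tfrac12\sum_{x,y}A(x,y)(f_x-f_y)^2 .
\]
Writing $f_x-f_y$ as a sum of gradients along a shortest path, chosen
covariantly, we obtain $A=\nabla^*a\nabla$ with $a$ local and symmetric. In the
same way, any local kernel with zero row sums has the form $\Theta\nabla$.

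\emph{The formula.} Work in the Hilbert space of covariant functions on $\cM$
with squared norm $\E\int_{\cM_0}|u|^2d\mu$. This is the ``point of view of the
particle'' of \cite{sldc}. There $\cL$ is unitary, $P$ is an orthogonal
projection, and $\|\cL_s\|<1$ for $\Rea s>0$. Summing over the number of
collisions,
\[
  \bar m\,\hat\cC(s)=\Gamma_1(s)+\E\int_{\cM_0}\cV_s(1-\cL_s)^{-1}\cV_s1\,d\mu .
\]
The term $\Gamma_1$ is the contribution of a single flight. It is entire, and
$\Gamma_1(0)=\frac12\E\int_{\cM_0}\Delta^2d\mu$ for both clocks. The Schur
complement formula reads
\[
  (1-\cL_s)^{-1}=\cR_s+(1+\cR_s\cL_s)\,P(1-\cK_s)^{-1}P\,(1+\cL_s\cR_s).
\]
Together with time reversal, it gives
\begin{equation}\label{schur}
  \bar m\,\hat\cC(s)=\Gamma_0(s)-\la B_s,L_s^{-1}B_s\ra,\qquad
  \Gamma_0=\Gamma_1+\E\int_{\cM_0}\cV_s\cR_s\cV_s1\,d\mu .
\end{equation}
In collision time, Theorem \ref{thm-mem}(b) makes $L_s$ invertible on $H$ for
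$s\in i\R\setminus2\pi i\Z$. This proves the last assertion of the proposition.

Next, $\cV_01=(1-\cL)q$. From $\cR_0(1-\cL)(1-P)=1-P$ one gets
\[
  P(1+\cL\cR_0)(1-\cL)=(1-\cK_0)P .
\]
Hence $B_0=A(Pq)=b+Ag$, where $g_x=(Pq)_x-x\cdot\e$ is a local field. Write
$B_s=b+L_sg+sh_s$. Then (\ref{red}) holds with
$\Gamma=\Gamma_0-2\la g,b+sh_s\ra-\la g,L_sg\ra$.

To prove (\ref{Ls}), note that $\cR_s1=0$ and that
$\int_{\cM_x}\cL\tau\,d\mu=m_x$, by time reversal. Therefore
\[
  (E_01)_x=\sum_y\mathsf k(x,y),\qquad
  \mathsf k(x,y)=\int_{\cM_x}\cL\cR_0\cL[\tau]1_{\cM_y}\,d\mu .
\]
Since $P\cR_0=0$, the columns of $\mathsf k$ have zero sums. So
$\frac12(E_0-\mathsf k+\mathsf k^T)$ has zero row sums, and we take it as
$\Theta\nabla$. This proves the proposition.

\emph{Proof of (\ref{gk}).} For $s\in\Sigma$ let
$\|F\|_s^2=\|\nabla F\|_H^2+|s|\,\|F\|_H^2$, and let $\|\cdot\|_{-s}$ be the
dual norm. We have $|\la\overline F,(A+sM)F\ra|\ge\|F\|_s^2/C$. By (\ref{Ls}),
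the form of $sE_s$ is $O(|s|^{1/2})$ in the norm $\|\cdot\|_s$. So, for small
$\delta$, $L_s$ is invertible on $\Sigma$ and
\begin{equation}\label{pert}
  G_s=O(1),\qquad L_s^{-1}-G_s=O(|s|^{1/2})\qquad
  \text{from }\|\cdot\|_{-s}\text{ to }\|\cdot\|_s .
\end{equation}
Since $\|b\|_{-s}\le C$ and $\|sh_s\|_{-s}\le C|s|^{1/2}$, (\ref{kv}) gives
\[
  \bar m\,\hat\cC(0^+)=\Gamma(0)-\la\e,a\e\ra+\sigma_{11}.
\]
This value does not depend on the clock, so we work in collision time. There
$\hat\cC(s)$ is $(1-e^{-s})^2e^s/2$ times the generating function of the mean
square displacement. Its limit is thus unchanged if $q$ is replaced by
$x\cdot\e$ on $\cM_x$, which is a bounded change. With this choice $g=0$ and
$\Gamma=\Gamma_0$.

Now replace $\cL$ by $\cL[e^{t\Delta}]$ in $\cK_0$. This multiplies the entry
$(x,y)$ by $e^{t(x-y)\cdot\e}$. Compute the coefficient of $t^2$ in
$\E\int_{\cM_0}\cK_01\,d\mu$ in two ways. From the entries it is
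$-\frac12\E\sum_yA(0,y)(y\cdot\e)^2=\la\e,a\e\ra$. From the definition of
$\cK_0$ it is $\Gamma_0(0)$, because $(1-P)\cL1=0$ and
$\E\int_{\cM_0}\cL(1-P)u\,d\mu=0$. This proves (\ref{gk}). \qed

\subsection{Proof of Theorem \ref{thm-spec}}

In this subsection $s$ is real. Conjugating $A$ by $e^{t\cdot x}$ changes it by
$O(|t|)$ in norm. Hence, for $0<s\le2$,
\begin{equation}\label{ct}
  |G_s(x,y)|\le Cs^{-1}e^{-\gamma s|x-y|},
\end{equation}
and $G_s$ is defined on bounded functions for every $\om$. Let $g$ denote
either of the fields $1$ and $m$, and put $u_{s,k}=\sqrt s\,G_s(ge_k)$.

\begin{lemma}\label{lem-mom}
Let $u$ be $\phi_s$ or $u_{s,k}$, and
$X_x=1+|\nabla u(x)|+\sqrt s\,|u(x)|$. Then $\E X_0^8\le C$, uniformly in
$s\in(0,2]$ and $k$.
\end{lemma}

\begin{proof}
We follow \cite{mao,bmn}. The field $X$ is stationary, it is bounded for fixed
$s$, and $\E X_0^2\le C$ by the energy estimate. Put
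$\tilde X_z=\sum_ye^{-\gamma|y-z|}X_y$. If $\om'$ differs from $\om$ only at
$z$, then by locality
\begin{equation}\label{sens}
  (A+sM)(u-u')=\nabla^*F_1+\sqrt s\,F_2,\qquad
  |F_1(y)|+|F_2(y)|\le Ce^{-\gamma|y-z|}\tilde X'_z .
\end{equation}
The operator
$\mathcal G:(F_1,F_2)\mapsto(\nabla,\sqrt s)\,G_s(\nabla^*F_1+\sqrt sF_2)$ is
uniformly bounded on $\ell^2$. Using this with $\om$ and $\om'$ exchanged, we
get $\tilde X'_z\le C\tilde X_z$. Thus
\[
  |X_0-X_0'|^2\le\Upsilon_z^2:=C\,\mathsf k(0,z)\tilde X_z^2,\qquad
  \mathsf k(x,z):=\sum_y|\mathcal G(x,y)|^2e^{-\gamma|y-z|}.
\]
The row and column sums of $\mathsf k$ are bounded. Let
$\Upsilon^2=\sum_z\Upsilon_z^2$. By Jensen's inequality and stationarity,
\[
  \E\Upsilon^8\le C\,\E\sum_z\mathsf k(0,z)\tilde X_z^8
  =C\,\E\Big[\tilde X_0^8\sum_x\mathsf k(x,0)\Big]\le C\,\E X_0^8 .
\]
A product measure satisfies
$\operatorname{Ent}(Z^2)\le2\,\E\sum_z(\operatorname{osc}_zZ)^2$ for bounded
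$Z\ge0$, where $\operatorname{osc}_z$ is the oscillation in $\om_z$. (Use the
tensorization of entropy and $t^2\log t^2-t^2+1\le2(1-t)^2$ on $[0,1]$.) For
$Z=X_0^4$ we have $\operatorname{osc}_zZ\le8(X_0+\Upsilon)^3\Upsilon_z$. So the
density $\pi=X_0^8/\E X_0^8$ satisfies $\E[\pi\log\pi]\le C$. By Jensen's
inequality,
\[
  \frac{\E X_0^2}{(\E X_0^8)^{1/4}}=\E\pi^{1/4}
  \ge\exp\big(-\tfrac34\E[\pi\log\pi]\big)\ge\frac1C .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem-bloch}
Fix $\kappa\in\R^d$ and let $k=\sqrt s\,\kappa$. As $s\to0$, at each site and
in $L^4(\PP)$,
\[
  \sqrt s\,u_{s,k}\to f_*:=\frac{\E g}{\bar m+\kappa\cdot\sigma\kappa},\qquad
  \nabla u_{s,k}\to if_*\Psi^\kappa .
\]
\end{lemma}

\begin{proof}
Write $\sqrt s\,u_{s,k}=e_kf$ with $f\in H$. Put $\nabla^k=e_{-k}\nabla e_k$
and $a^k=e_{-k}\,a\,e_k$, so that $a^k\to a$ in norm. For all $h\in H$,
\[
  \mathcal E_s(h,f):=s^{-1}\la\overline{\nabla^kh},a^k\nabla^kf\ra
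  +\la\overline h,mf\ra=\la\overline h,g\ra .
\]
Hence $f$ and $F=s^{-1/2}\nabla^kf$ are bounded, and $\nabla f\to0$. Along a
subsequence, $f$ converges weakly to a constant $f_\infty$, and $F$ converges
weakly to an element $F_\infty$ of $if_\infty\kappa+\overline{\nabla H}$.
Testing with $\sqrt s\,h$ gives $\nabla^*aF_\infty=0$, so
$F_\infty=if_\infty\Psi^\kappa$. Testing with $1$ gives $f_\infty=f_*$.

For $\tilde f=f_*(1+i\sqrt s\,h)$ with $h$ real, we then have
\begin{align*}
  \mathcal E_s(f-\tilde f,f-\tilde f)
  &=\la\overline f,g\ra-2\Rea\la\overline{\tilde f},g\ra+\mathcal E_s(\tilde f,\tilde f)\\
  &\to f_*^2\big(\la\kappa+\nabla h,a(\kappa+\nabla h)\ra-\kappa\cdot\sigma\kappa\big).
\end{align*}
This is as small as we wish if $\kappa+\nabla h$ is close to $\Psi^\kappa$. By
coercivity, the convergence is strong in $L^2$. Lemma \ref{lem-mom} upgrades it
to $L^4$.
\end{proof}

\emph{The covariance formula.} In the Hoeffding decomposition of $H$,
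$\partial_z$ is the projection on the components that involve the site $z$,
and $\cN$ multiplies each component by its number of sites. Hence
$\operatorname{Cov}(F,\tilde F)=\sum_z\la\partial_zF,\cN^{-1}\partial_z\tilde F\ra$.
For a real field $F$ put $Z_F(k)=\sum_xe_k(x)\,\partial_0F_x$. For the fields
below, this series converges absolutely by (\ref{ct}). By stationarity and
Plancherel's theorem,
\begin{equation}\label{cov}
  \operatorname{Cov}(F_0,\tilde F_0)=\int_{[-\pi,\pi]^d}
  \la\overline{Z_F(k)},\cN^{-1}Z_{\tilde F}(k)\ra\,\frac{dk}{(2\pi)^d}.
\end{equation}
Let $\om'$ be resampled at $0$. Then
\[
  \phi_s-\phi_s'=-G_s\big[\nabla^*(a-a')(\e+\nabla\phi_s')+s(m-m')\phi_s'\big].
\]
Since $G_s$ is symmetric,
\begin{align*}
  \sqrt s\,Z_{g\phi_s}(k)=\E'\Big[&-\big(\nabla u_{s,k},(a-a')(\e+\nabla\phi_s')\big)\\
  &-\big(\sqrt s\,u_{s,k},(m-m')\sqrt s\,\phi_s'\big)
  +\big(e_k,(g-g')\sqrt s\,\phi_s'\big)\Big].
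\end{align*}
By Lemma \ref{lem-mom} this is bounded in $H$, uniformly in $s\le2$ and $k$.
By the same lemma, the limits (\ref{kv}) hold in $L^4$. With Lemma
\ref{lem-bloch} we find, for fixed $\beta>0$ and $\kappa$,
\begin{equation}\label{Zlim}
  \sqrt s\,Z_{g\phi_{\beta s}}(\sqrt s\,\kappa)\ \longrightarrow\
  \frac{-i\,(\E g)\,Y^\kappa}{\beta\bar m+\kappa\cdot\sigma\kappa}
  \qquad\text{in }H .
\end{equation}
In particular, $Y^\kappa$ belongs to $H$ and has mean zero.

\emph{The upper bound.} For $\beta\in(1,2]$ let $\psi=\phi_s-\phi_{\beta s}$.
Since $\E[m\psi]=0$,
\[
  I_\beta(s):=\operatorname{Cov}(m_0\psi_0,\psi_0)=\E[m\psi^2]
  =\int\Big(\frac1{\lambda+s}-\frac1{\lambda+\beta s}\Big)^2\nu(d\lambda).
\]
Let $s\le1$, and split (\ref{cov}) at $|k|=K\sqrt s$. The inner part is at most
$CK^ds^{d/2-1}$. By the Cauchy--Schwarz inequality, the outer part is at most
\begin{equation}\label{outer}
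  C\,I_\beta(s)^{1/2}\,\frac{\|\nabla\psi\|_H}{K\sqrt s}.
\end{equation}
By coercivity and the spectral theorem,
\begin{equation}\label{grad}
  s^{-1}\|\nabla\psi\|_H^2\le C\int\frac{s\lambda\,\nu(d\lambda)}{(\lambda+s)^4}
  \le C\sum_{j\ge0}2^{-j}I_2(2^js).
\end{equation}
Since $I_2(s)\le Cs^{-2}$, the number $N=\sup_{s\ge s_0}s^{1-d/2}I_2(s)$ is
finite for each $s_0>0$. The bounds above give $N\le CK^d+CK^{-2}N$. For large
$K$, this bounds $N$ independently of $s_0$. Hence
\[
  \nu([0,s])\le Cs^2I_2(s)\le Cs^{1+d/2}.
\]

\emph{The limit.} By (\ref{grad}), the term (\ref{outer}) is now at most
$CK^{-1}s^{d/2-1}$. In the inner part use (\ref{Zlim}) and dominated
convergence, and then let $K\to\infty$. We obtain
\[
  \lim_{s\to0}s^{1-d/2}I_\beta(s)
  =\int\Big(\frac1{\lambda+1}-\frac1{\lambda+\beta}\Big)^2\nu_*(d\lambda),
\]
where $\nu_*$ is the image of
$\bar m^{-1}(2\pi)^{-d}(\kappa\cdot V\kappa)\,d\kappa$ under
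$\kappa\mapsto\kappa\cdot D\kappa$.

The measures $s^{-1-d/2}\nu(s\,\cdot)$ give mass at most $C\lambda^{1+d/2}$ to
$[0,\lambda]$. Any vague limit of them, as $s\to0$, agrees with $\nu_*$ on
$(\lambda+t)^{-2}(\lambda+\beta t)^{-2}$ for all $t>0$, by scaling. Letting
$\beta\downarrow1$, it agrees with $\nu_*$ on $(\lambda+t)^{-4}$. By uniqueness
of the Stieltjes transform it equals $\nu_*$. Therefore
\[
  t^{1+d/2}\rho(t)\to\int e^{-\lambda}\,\nu_*(d\lambda)
  =\frac1{\bar m}\int(\kappa\cdot V\kappa)\,e^{-\kappa\cdot D\kappa}
  \frac{d\kappa}{(2\pi)^d}=\bar m\,c .\qquad\qed
\]

\subsection{Proof of Proposition \ref{prop-exp}}

By (\ref{pert}), formula (\ref{red}) continues $\hat\cC$ to $\Sigma$. Put
$r_s=h_s+E_s\phi_s$, so that $b+sh_s=-L_s\phi_s+sr_s$. Expanding,
\begin{equation}\label{expand}
\begin{split}
  \la b+sh_s,L_s^{-1}(b+sh_s)\ra={}&\la b,G_sb\ra
  -s\big(2\la h_s,\phi_s\ra+\la\phi_s,E_s\phi_s\ra\big)\\
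  &+s^2\la r_s,L_s^{-1}r_s\ra .
\end{split}
\end{equation}
On $\Sigma$ we have $|\lambda+s|\ge(\lambda+|s|)/C$. Write
$\nabla\phi_0=\Psi^{\e}-\e$. The bound on $\nu$ in Theorem \ref{thm-spec} gives
\begin{equation}\label{phis}
  \|\nabla\phi_s-\nabla\phi_0\|_H\le C|s|^{d/4},\qquad
  \|\phi_s\|_H^2\le
  \begin{cases}C|s|^{-1/2},&d=1,\\ C\log(1/|s|),&d=2.\end{cases}
\end{equation}
Let $F=h_0+\Theta\nabla\phi_0$. By (\ref{Ls}) and (\ref{phis}),
$\|r_s-F\|_{-s}=o(|s|^{-1/2})$. By (\ref{pert}) and the spectral theorem, the
last term of (\ref{expand}) is
\[
  s\la F,sG_sF\ra+o(s)=s\,(\E F)^2/\bar m+o(s).
\]
The bracket in (\ref{expand}) equals
$2\la F,\phi_s\ra+O(|s|^{d/4}\|\phi_s\|_H+|s|\,\|\phi_s\|_H^2)$. For $d=1$ this
is $O(|s|^{-1/4})$, and the proof is complete. For $d=2$ it is
$2\la F,\phi_s\ra+o(1)$, and it remains to show that $\la F,\phi_s\ra$ converges
as $s\to0$.

Let $\tilde F=F-(\E F/\bar m)\,m$, and let $\tilde F^{[R]}$ be its average over
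a box of side $R$. Replace $\nabla\phi_0$ by $\nabla\phi_t$, with $0<t\le1$. By
(\ref{phis}) this changes $\tilde F$ by $O(t^{1/2})$ in $H$. By (\ref{ct}) and
(\ref{sens}), a change of $\om_z$ alters the new field at $x$ by at most
$Ct^{-C}e^{-\gamma t|x-z|}$. The Efron--Stein inequality then gives
$\|\tilde F^{[R]}\|_H\le Ct^{1/2}+Ct^{-C}R^{-1}$. Taking $t$ to be a small
negative power of $R$, we get $\|\tilde F^{[R]}\|_H\le CR^{-\gamma}$.

Let $f$ lie in the spectral subspace of $M^{-1}A$ for the interval
$(0,\lambda]$. Then $\E[mf]=0$ and $\|\nabla f\|_H\le C\sqrt\lambda\,\|f\|_H$.
So, with $R\approx\lambda^{-1/4}$,
\[
  |\la F,f\ra|=|\la\tilde F,f\ra|
  \le\big(\|\tilde F^{[R]}\|_H+CR\sqrt\lambda\big)\|f\|_H
  \le C\lambda^{\gamma}\|f\|_H .
\]
The spectral component of $\phi_s$ in $(\lambda/2,\lambda]$ has norm at most
$C\lambda^{-1}\nu([0,\lambda])^{1/2}\le C$, and it converges as $s\to0$. Summing
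over dyadic $\lambda$, we conclude by dominated convergence. \qed

\subsection{Proof of Theorem \ref{thm-pos}}

Suppose $c=0$. Then $V=0$, and so $Y^{\e}=0$ almost surely. We show that every
periodic configuration has conductivity $\sigma_{11}$. The idea is that no
finite change of the gas can be detected from far away, whereas a large slab
with a different conductivity can.

\emph{Finite changes.} Let $\cP$ be the orthogonal projection of $\ell^2$
vector fields onto the closure of the gradients. On its range, $\cP a\cP$ is at
least $\kappa_0$ for every configuration. Almost surely $\Psi=\Psi^{\e}(\om)$
grows at most polynomially and $a\Psi$ is divergence-free. If $\om'$ differs
from such an $\om$ at finitely many sites, let $\Xi$ be the unique element of
the range of $\cP$ with
\[
  \cP a'\Xi=\cP(a-a')\Psi,
\]
and define
\[
  \Psi'=\Psi+\Xi,\qquad \alpha(\om,\om')=(\Psi,(a-a')\Psi').
\]
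The field $a'\Psi'$ is divergence-free, and $\alpha$ is continuous in the
modified coordinates.

If these coordinates are resampled independently, then $\Psi'=\Psi^{\e}(\om')$
almost surely. Indeed, by (\ref{sens}), $\nabla\phi_s'-\nabla\phi_s$ lies in
the range of $\cP$ and has bounded expected squared $\ell^2$ norm. Its weak
limit therefore lies in that range, and it solves the equation for $\Xi$.

For a third configuration $\om''$, put $\Xi'=\Psi''-\Psi'$. Then
\begin{align*}
  \alpha(\om,\om')+\alpha(\om',\om'')-\alpha(\om,\om'')
  &=-((a-a')\Psi,\Xi')+(\Xi,(a'-a'')\Psi'')\\
  &=-(a'\Xi,\Xi')+(\Xi,a'\Xi')=0 .
\end{align*}
Let $\om'$ and $\om''$ be independent resamplings at $0$, and average over
$\om_0''$. This gives $\alpha(\om,\om')=Y^{\e}(\om)-Y^{\e}(\om')=0$ almost
surely. Changing one site at a time, the same holds when any finite set is
resampled. By continuity and (A1), for almost every $\om$,
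\begin{equation}\label{cloak}
  \alpha(\om,\om')=0\quad\text{for every finite modification $\om'$ of $\om$.}
\end{equation}

\emph{A slab.} Let $\om^\circ$ be a uniformly random translate of a periodic
configuration, independent of $\om$. Its law is stationary and ergodic. We
mark the associated objects with $\circ$. By (\ref{gk}), its conductivity is
$\sigma^\circ_{11}$. Put $t=\sigma_{11}/\sigma^\circ_{11}$, let $\Psi^\circ$ be
the corrected gradient of $\om^\circ$ with mean $t\e$, and set $J=a\Psi$,
$J^\circ=a^\circ\Psi^\circ$. Then $\E J$ and $\E J^\circ$ have the same first
component.

Let $B=[1,\ell]$ if $d=1$ and $B=[1,\ell]\times[1,\ell^2]$ if $d=2$. Let $\om'$
equal $\om^\circ$ in $B$ and $\om$ outside. Write $F\approx\tilde F$ if
$\E\|F-\tilde F\|_{\ell^2}^2=o(|B|)$ as $\ell\to\infty$.

The projection $\cP$ is a Fourier multiplier whose symbol is continuous away
from $k=0$. The density $|\widehat{1_B}|^2/|B|$ concentrates at $k=0$, and for
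$d=2$ it concentrates on $|k_2|\ll|k_1|$. It follows that
$\cP(1_Bp)\approx1_B(p\cdot\e)\e$ for a constant vector $p$. An ergodic field
$F$ of mean zero has a spatial spectral measure with no atom at $0$. By
dominated convergence, $\cP(1_BF)\approx0$ if $F$ is divergence-free, and
$\cP(1_BF)\approx1_BF$ if $F$ is a limit of gradients. Therefore, with
$\tilde\Xi=1_B(\Psi^\circ-\Psi)$,
\[
  \cP\tilde\Xi\approx\tilde\Xi,\qquad \cP\big(1_B(J^\circ-J)\big)\approx0 .
\]
By locality, $a'$ is close to $a^\circ$ inside $B$ and to $a$ outside, with an
error exponentially small in the distance from $\partial B$. Thus
\[
  a'\tilde\Xi-(a-a')\Psi=a'(1_B\Psi^\circ+1_{B^c}\Psi)-J\approx1_B(J^\circ-J).
\]
Hence $\cP a'(\cP\tilde\Xi-\Xi)\approx0$, and coercivity gives
$\Xi\approx\tilde\Xi$. Using locality again, and the independence of $\om$ and
$\om^\circ$,
\[
  \frac{\E\,\alpha(\om,\om')}{|B|}\ \longrightarrow\
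  \E J\cdot\E\Psi^\circ-\E\Psi\cdot\E J^\circ=t\,(\sigma_{11}-\sigma^\circ_{11}).
\]
By (\ref{cloak}), $\sigma^\circ_{11}=\sigma_{11}$. \qed

\appendix
\section{Appendix: An example with a non-zero tail}

We construct a gas of discs with two types of cells, to which Theorem
\ref{thm-pos} applies. The two types come from one periodic gas, taken at two
different scales.

Replace the sides of the unit square by slightly curved circular arcs, with
opposite sides translates of each other. The $\Z^2$-translates of the resulting
domain tile the plane. Let $Z$ be the union of their boundaries, and put
$Z_1=Z\cup(2Z+\Z^2)$. Take a $\Z^2$-periodic gas of disjoint discs with finite
horizon, and shrink it by a large integer factor $n$. Remove the discs that
meet $Z_1$, and call the result $\mathcal O$.

Both $\mathcal O$ and $\frac12\mathcal O$ are $\Z^2$-periodic and avoid $Z$. Let
$\Omega$ consist of two local configurations: the discs of $\mathcal O$ inside
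one tile, and the discs of $\frac12\mathcal O$ inside the same tile. Give them
any two positive probabilities. Then (A1) and (A2) hold, and the scatterers are
disjoint.

The set $Z_2=Z_1\cup\frac12Z_1$ is a periodic, locally finite union of circular
arcs, so it contains no segment. By compactness there is $l>0$ such that every
unit segment contains a segment of length $l$ at distance at least $l$ from
$Z_2$. The smaller segment lies in a single tile. If $n$ is large, it meets the
interior of a disc of $\mathcal O$ and of a disc of $\frac12\mathcal O$. So (A3)
holds, whatever the types of the cells.

The two constant configurations are $\mathcal O$ and $\frac12\mathcal O$. In
collision time, halving all lengths doubles $\bar m$ and divides the diffusion
coefficient by four. It therefore halves the conductivity, which is positive.
Theorem \ref{thm-pos} gives $c>0$. Taking the quotient by the vertical unit
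translation gives a Lorentz tube with the same property.

\begin{thebibliography}{99}
\small

\bibitem{al} R.~Aimino, C.~Liverani, \emph{Deterministic walks in random
environment}, Ann. Probab. \textbf{48} (2020).

\bibitem{aw} B.~J.~Alder, T.~E.~Wainwright, \emph{Decay of the velocity
autocorrelation function}, Phys. Rev. A \textbf{1} (1970).

\bibitem{bdl} V.~Baladi, M.~F.~Demers, C.~Liverani, \emph{Exponential decay of
correlations for finite horizon Sinai billiard flows}, Invent. Math.
\textbf{211} (2018).

\bibitem{vb} H.~van Beijeren, \emph{Transport properties of stochastic Lorentz
models}, Rev. Mod. Phys. \textbf{54} (1982).

\bibitem{bmn} J.~Ben-Artzi, D.~Marahrens, S.~Neukamm, \emph{Moment bounds on the
corrector of stochastic homogenization of non-symmetric elliptic finite
difference equations}, arXiv:1407.6984.

\bibitem{cl} G.~Canestrari, M.~Lenci, \emph{K-mixing for aperiodic Lorentz
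gases}, arXiv:2607.24498.

\bibitem{cm} N.~Chernov, R.~Markarian, \emph{Chaotic billiards}, Amer. Math.
Soc., 2006.

\bibitem{cls} G.~Cristadoro, M.~Lenci, M.~Seri, \emph{Recurrence for quenched
random Lorentz tubes}, Chaos \textbf{20} (2010).

\bibitem{dl1} M.~F.~Demers, C.~Liverani, \emph{Projective cones for sequential
dispersing billiards}, Comm. Math. Phys. \textbf{401} (2023).

\bibitem{dl2} M.~F.~Demers, C.~Liverani, \emph{Recent progress in the
application of transfer operators to dispersing billiards}, arXiv:2606.10155.

\bibitem{dpz} M.~F.~Demers, F.~P\`ene, H.-K.~Zhang, \emph{Local limit theorem for
randomly deforming billiards}, Comm. Math. Phys. \textbf{375} (2020);
arXiv:1902.06850.

\bibitem{dz1} M.~F.~Demers, H.-K.~Zhang, \emph{Spectral analysis of the transfer
operator for the Lorentz gas}, J. Mod. Dyn. \textbf{5} (2011).

\bibitem{dz2} M.~F.~Demers, H.-K.~Zhang, \emph{A functional analytic approach to
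perturbations of the Lorentz gas}, Comm. Math. Phys. \textbf{324} (2013).

\bibitem{dz3} M.~F.~Demers, H.-K.~Zhang, \emph{Spectral analysis of hyperbolic
systems with singularities}, Nonlinearity \textbf{27} (2014).

\bibitem{dsv} D.~Dolgopyat, D.~Sz\'asz, T.~Varj\'u, \emph{Limit theorems for
locally perturbed planar Lorentz processes}, Duke Math. J. \textbf{148} (2009).

\bibitem{emdb} M.~H.~Ernst, J.~Machta, J.~R.~Dorfman, H.~van Beijeren,
\emph{Long time tails in stationary random media. I. Theory}, J. Stat. Phys.
\textbf{34} (1984).

\bibitem{ew} M.~H.~Ernst, A.~Weyland, \emph{Long time behaviour of the velocity
auto-correlation function in a Lorentz gas}, Phys. Lett. A \textbf{34} (1971).

\bibitem{gno} A.~Gloria, S.~Neukamm, F.~Otto, \emph{Quantification of ergodicity
in stochastic homogenization: optimal bounds via spectral gap on Glauber
dynamics}, Invent. Math. \textbf{199} (2015).

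\bibitem{hf} F.~H\"ofling, T.~Franosch, \emph{Crossover in the slow decay of
dynamic correlations in the Lorentz model}, Phys. Rev. Lett. \textbf{98} (2007).

\bibitem{kv} C.~Kipnis, S.~R.~S.~Varadhan, \emph{Central limit theorem for
additive functionals of reversible Markov processes and applications to simple
exclusions}, Comm. Math. Phys. \textbf{104} (1986).

\bibitem{l1} M.~Lenci, \emph{Aperiodic Lorentz gas: recurrence and ergodicity},
Ergodic Theory Dynam. Systems \textbf{23} (2003); arXiv:math/0206299.

\bibitem{lt} C.~Lutsko, B.~T\'oth, \emph{Invariance principle for the random
Lorentz gas---beyond the Boltzmann--Grad limit}, Comm. Math. Phys. \textbf{379}
(2020).

\bibitem{mao} D.~Marahrens, F.~Otto, \emph{Annealed estimates on the Green
function}, Probab. Theory Related Fields \textbf{163} (2015).

\bibitem{mori} H.~Mori, \emph{Transport, collective motion, and Brownian
motion}, Progr. Theoret. Phys. \textbf{33} (1965).

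\bibitem{moo} J.-C.~Mourrat, F.~Otto, \emph{Correlation structure of the
corrector in stochastic homogenization}, Ann. Probab. \textbf{44} (2016).

\bibitem{sldc} M.~Seri, M.~Lenci, M.~Degli Esposti, G.~Cristadoro,
\emph{Recurrence and higher ergodic properties for quenched random Lorentz tubes
in dimension bigger than two}, J. Stat. Phys. \textbf{144} (2011).

\bibitem{y} L.-S.~Young, \emph{Statistical properties of dynamical systems with
some hyperbolicity}, Ann. of Math. \textbf{147} (1998).

\bibitem{z} R.~Zwanzig, \emph{Ensemble method in the theory of
irreversibility}, J. Chem. Phys. \textbf{33} (1960).

\end{thebibliography}

\end{document}
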